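\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Holomorphic sectional curvature bounded below]
{Poincar\'e and Harnack inequalities on K\"ahler manifolds with holomorphic sectional curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C55, Secondary 53C21, 58J35, 58J50.}
\keywords{Holomorphic sectional curvature, Poincar\'e inequality, Harnack inequality, First eigenvalue, Liouville theorem.}

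\begin{abstract}
We prove that a lower bound for the holomorphic sectional curvature of a complete K\"ahler manifold implies volume doubling and the $L^1$ Poincar\'e inequality, with no assumption on the Ricci curvature. It follows that the first eigenvalue of a compact K\"ahler manifold is bounded below in terms of the dimension, the diameter, and this curvature bound. When the holomorphic sectional curvature is semi-positive, we obtain the parabolic Harnack inequality, Gaussian bounds for the heat kernel, and Yau's Liouville theorem. We also show that the Cheng--Yau gradient estimate fails under the same assumption.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec-1}

Much of the analysis on complete Riemannian manifolds rests on a lower bound for the Ricci curvature. Yau proved in \cite{Yau75a} that positive harmonic functions are constant when the Ricci curvature is semi-positive, and Cheng--Yau localized this as a gradient estimate in \cite{CY75}. Answering a question raised by \cite{Yau75b}, Li--Yau bounded the first eigenvalue from below by the dimension, the diameter, and the Ricci lower bound (see \cite{LY80}, and \cite{ZY84} for a sharp form). The same hypothesis gives Buser's Poincar\'e inequality \cite{Bus82} and the parabolic Harnack inequality of \cite{LY86}.

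On a K\"ahler manifold $(X,g)$ one may instead bound the \textit{holomorphic sectional curvature} $H_g$. This is a different condition. For instance, every Hirzebruch surface $\mathbb{F}_k$ has a K\"ahler metric with $H_g>0$ by \cite{Hit75}, but for $k\geq 3$ it has none with semi-positive Ricci curvature. Nevertheless, $H_g$ is known to control holomorphic objects. Liu proved the three circle theorem and the Liouville theorem for holomorphic functions under $H_g\geq 0$ in \cite{Liu16}, and a count of holomorphic sections gives a sharp bound for the total volume under $H_g\geq 2$ (see \cite{DS26}).

Less is known about the Laplacian. The comparison theorems of Ni--Zheng \cite{NZ18} and the eigenvalue estimate of Li--Wang \cite{LW21} require, in addition, a lower bound for the orthogonal Ricci curvature, and the two bounds together control the Ricci curvature. The first estimate involving $H_g$ alone is due to Wang--Yang \cite{WY25}, who showed that $H_g\geq 2$ implies $\lambda_1>320/81$. Their conjecture that $\lambda_1\geq 4$ has just been proved by Fan--Wang--Yang in \cite{FWY26}. These estimates are of Lichnerowicz type, and they give nothing once the lower bound for $H_g$ is zero or negative. As far as we know, both parts of the following problem have remained open.

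\begin{prob}\label{prob-main}
Let $(X,g)$ be a complete K\"ahler manifold of dimension $n$ with $H_g\geq -K$, where $K\geq0$.
\begin{itemize}
\item[(1)] If $X$ is compact, is $\lambda_1$ bounded below in terms of $n$, $K$, and the diameter?
\item[(2)] If $K=0$, do the Harnack inequality and the Liouville theorem hold for positive harmonic functions?
\end{itemize}
\end{prob}

In this paper, we answer both questions affirmatively. The main result is the following theorem. We write $|A|$ for the volume of a set $A$ and $u_A$ for the mean of $u$ on $A$.

\begin{theo}\label{thm-main}
For every $n$ there is a constant $C_n\geq 1$ with the following property. Let $(X,g)$ be a complete K\"ahler manifold of dimension $n$ with $H_g\geq -K$, where $K\geq 0$. Let $B=B(x,r)$ be a ball with $C_n\sqrt{K}\,r\leq 1$. Then the following statements hold\,$:$
\begin{itemize}
\item[(1)] $|B(x,2r)|\leq C_n|B(x,r)|$.
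\item[(2)] Every smooth function $u$ on $X$ satisfies
$$
\int_B|u-u_B|\leq C_n\, r\int_{B(x,C_nr)}|\nabla u|.
$$
\end{itemize}
\end{theo}

For compact manifolds, this gives an estimate of the same form as that of Li--Yau.

\begin{cor}\label{cor-eigen}
Let $(X,g)$ be a compact K\"ahler manifold of dimension $n$ and diameter $D$ with $H_g\geq -K$, where $K\geq0$. Then
$$
\lambda_1\geq D^{-2}\exp\big(-C(1+\sqrt{K}D)\big),
$$
where $C$ depends only on $n$.
\end{cor}

For $K=0$, Theorem \ref{thm-main} applies to all balls, and we obtain the following.

\begin{cor}\label{cor-harnack}
Let $(X,g)$ be a complete K\"ahler manifold of dimension $n$ with $H_g\geq 0$. Then the following statements hold, with $C$ depending only on $n$\,$:$
\begin{itemize}
\item[(1)] Every positive solution of the heat equation on $(0,4r^2)\times B(x,2r)$ satisfies
$$
\sup_{(r^2,2r^2)\times B(x,r)}u\leq C\inf_{(3r^2,4r^2)\times B(x,r)}u.
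$$
\item[(2)] The heat kernel satisfies
$$
\frac{e^{-Cd(x,y)^2/t}}{C|B(x,\sqrt t)|}\leq p_t(x,y)\leq \frac{Ce^{-d(x,y)^2/(Ct)}}{|B(x,\sqrt t)|}.
$$
\item[(3)] Every positive harmonic function on $X$ is constant. The harmonic functions of polynomial growth of any given degree form a finite dimensional space.
\end{itemize}
\end{cor}

Our constants are far from optimal, and in particular we do not recover the sharp constant of \cite{FWY26}. On the other hand, the classical route to these corollaries, through gradient estimates, is not available. The Cheng--Yau estimate forces harmonic functions of sublinear growth to be constant, so the next theorem shows that it is false under $H_g\geq0$.

\begin{theo}\label{thm-ex}
For every $n\geq 10$ there is a complete K\"ahler manifold of dimension $n$ with $H_g\geq 0$ which carries a non-constant harmonic function $u$ with $|u|=O\big((1+d(x,\cdot))^{8/(n-1)}\big)$.
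\end{theo}

The proof of Theorem \ref{thm-main} develops an idea of Matsumura \cite{Mat18}, which in turn builds on \cite{HW20}. For a morphism $\phi:X\to Y$, he splits the trace of the curvature of $\phi^*K_Y$ into a horizontal part and a vertical part. The hypothesis on $H_g$ is used only for the horizontal part. The vertical part, whose pointwise sign is not known, acquires a sign after a weighted application of Stokes's theorem. Related integral formulas appear in \cite{ZZ23} and \cite{WY25}.

We have no morphism, so we take the complex line spanned by the gradient of a real function as the horizontal direction. Stokes's theorem then leaves a remainder which is indefinite in general. The new point is to choose the function as the solution of a quasi-linear equation that makes this remainder positive. The equation behaves like a $p$-Laplace equation whose exponent grows like $(\log\sigma)^2$, where $\sigma$ is the density of the flux. This growth is fast enough to keep the solution essentially Lipschitz, and slow enough for the integral formula to control $\log\log\sigma$ along the flux. Hence most of the flux has bounded density, which is what Theorem \ref{thm-main} requires.

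Three auxiliary devices come from elsewhere. The use of $p$-Laplace fluxes with $p\to\infty$ for transporting mass goes back to \cite{EG99}. Second order integral estimates for such fluxes can be found in \cite{CM18}. The removal of critical points by adding a flat factor is as in \cite{HI01}.

Section \ref{Sec-2} contains two divergence formulas and the results we quote. All the statements above are proved in Section \ref{Sec-3}. Section \ref{Sec-4} lists some remaining questions.

\section{Preliminaries}\label{Sec-2}

Manifolds are connected and without boundary. The dimension of a K\"ahler manifold is its complex dimension, but we work with real tangent vectors. We denote by $H_g([e])$ the sectional curvature of the plane spanned by $e$ and $Je$, and we put $\Delta=\dv\nabla$. The letter $C$ stands for constants depending only on $n$.

\subsection{Horizontal and vertical directions of a function}\label{subsec-2-1}

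Let $\Psi$ be a smooth real function without critical points on a K\"ahler manifold. Put
$$
v:=|\nabla\Psi|,\qquad \nu:=\nabla\Psi/v,\qquad \xi:=J\nu .
$$
We call the span of $\nu$ and $\xi$ \textit{horizontal}, and its orthogonal complement $V$ \textit{vertical}. Regard $A:=v^{-1}\nabla^2\Psi$ as a symmetric endomorphism. We define functions $\tau,s,\alpha,m$ and vertical vector fields $a,b$ by
\begin{equation}\label{eq-def}
A\nu=\nabla\log v=\tau\nu+s\xi+a,\qquad A\xi=s\nu+\alpha\xi-Jb,\qquad m=\tr_VA.
\end{equation}
Let $S:=\frac12\big(\nabla^2\Psi-J(\nabla^2\Psi)J\big)$ be the part of the Hessian that commutes with $J$. Let $L$ be the $V\times V$ block of $S/v$, so that $\tr L=m$.

The first formula below contains the curvature only in the horizontal direction. The second one accounts for the vertical directions and contains no curvature.

\begin{lemm}\label{lem-div}
We have $\dv\nu=\alpha+m$ and
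\begin{align}
\dv(\alpha\nu-s\xi)&=\alpha m-H_g([\nu])-3\ip ab-|b|^2,\label{eq-hor}\\
\dv(m\nu-a+b)&=2\alpha m+m^2-2|L|^2+2\ip ab-2|b|^2.\label{eq-ver}
\end{align}
Moreover, we have
\begin{align}
v^2(m\nu-a+b)&=(\Delta\Psi)\nabla\Psi-2S\nabla\Psi,\label{eq-U}\\
2v^{-2}|S|^2&=(\tau+\alpha)^2+2|a-b|^2+2|L|^2.\label{eq-S}
\end{align}
\end{lemm}

\begin{proof}
Since $\nabla_e\nu=Ae-\ip{Ae}{\nu}\nu$ and $J$ is parallel, we have
$$
\nabla_\nu\nu=s\xi+a,\quad \nabla_\xi\nu=\alpha\xi-Jb,\quad
\nabla_\nu\xi=-s\nu+Ja,\quad \nabla_\xi\xi=-\alpha\nu+b.
$$
Also $\dv\nu=\alpha+m$, and $\dv\xi=-s$ because $\tr_V(JA)=0$.

Consider the $1$-form $\theta(e):=\ip{\nabla_e\nu}{\xi}=\ip{e}{A\xi}$. The definition of the curvature tensor gives
$$
d\theta(\nu,\xi)=-H_g([\nu])+\ip{\nabla_\xi\nu}{\nabla_\nu\xi}-\ip{\nabla_\nu\nu}{\nabla_\xi\xi}
=-H_g([\nu])-2\ip ab .
$$
On the other hand, $[\nu,\xi]=-s\nu-\alpha\xi+J(a+b)$, and hence
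$$
d\theta(\nu,\xi)=\nu(\alpha)-\xi(s)-\theta([\nu,\xi])=\nu(\alpha)-\xi(s)+s^2+\alpha^2+\ip ab+|b|^2 .
$$
Since $\dv(\alpha\nu-s\xi)=\nu(\alpha)+\alpha^2+\alpha m-\xi(s)+s^2$, comparing the two expressions proves (\ref{eq-hor}).

From (\ref{eq-def}) we get
$$
2v^{-1}S\nu=A\nu-JA\xi=(\tau+\alpha)\nu+a-b,\qquad v^{-1}\Delta\Psi=\tau+\alpha+m.
$$
This proves (\ref{eq-U}), and also (\ref{eq-S}) since $S$ commutes with $J$. The K\"ahler symmetry $\nabla_k\Psi_{i\bar j}=\nabla_i\Psi_{k\bar j}$, which expresses the closedness of $\partial\bar\partial\Psi$, gives $2\dv S=d\Delta\Psi$. Therefore the vector field $U$ in (\ref{eq-U}) satisfies
$$
v^{-2}\dv U=v^{-2}\big((\Delta\Psi)^2-2|S|^2\big)=2m(\tau+\alpha)+m^2-2|a-b|^2-2|L|^2.
$$
Adding $\ip{\nabla v^{-2}}{U}=-2m\tau+2\ip{a}{a-b}$, we obtain (\ref{eq-ver}).
\end{proof}

\subsection{Quasi-linear equations and Poincar\'e inequalities}\label{subsec-2-2}

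We use the following two known results. The first one combines the direct method, the $C^{1,\alpha}$ estimate in \cite[Chapter 4]{LU68} or \cite{Tol84}, and Schauder theory.

\begin{theo}\label{thm-pde}
Let $Y$ be a closed Riemannian manifold and $p>\max\{2,\dim_{\mathbb R}Y\}$. Let $\sigma:[1,\infty)\to(0,\infty)$ be smooth, with $\sigma'>0$ and $\sigma(v)=cv^{p-1}$ for large $v$. For every $f\in C^\infty(Y)$ with $\int_Yf=0$, there is $\psi\in C^\infty(Y)$ such that
$$
\dv\Big(\frac{\sigma(v)}{v}\nabla\psi\Big)=f,\qquad\text{where } v=\sqrt{1+|\nabla\psi|^2}.
$$
\end{theo}

Here $\psi$ minimizes $\int_Y(\Phi(v)+f\psi)$, where $\Phi'=\sigma$. The Hessian of $\Phi(v)$ with respect to $\nabla\psi$ is comparable to $v^{p-2}$, so the equation is non-degenerate.

\begin{theo}\label{thm-GS}
Suppose that a complete Riemannian manifold satisfies the inequalities $(1)$ and $(2)$ of Theorem \ref{thm-main} for all balls, with some constant $C_n$. Then the following statements hold, with constants depending only on $C_n$\,$:$
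\begin{itemize}
\item[(1)] \textup{(\cite[Section 9]{HK00})} $\int_B|u-u_B|^2\leq Cr^2\int_B|\nabla u|^2$ for every ball $B$ of radius $r$.
\item[(2)] \textup{(\cite{Gri91}, \cite{SC92})} The inequalities $(1)$ and $(2)$ of Corollary \ref{cor-harnack} hold.
\item[(3)] \textup{(\cite{CM97})} The harmonic functions of polynomial growth of any given degree form a finite dimensional space.
\end{itemize}
\end{theo}

\section{Proof of the results}\label{Sec-3}

\subsection{Vector fields with prescribed divergence}\label{subsec-3-1}

The curvature hypothesis enters only through the following theorem. It writes a function of mean zero as the divergence of a bounded vector field, up to a small error in $L^1$.

\begin{theo}\label{thm-flux}
There are constants $C_0=C_0(n)\geq1$ and $T=T(n,\eta)$, for $0<\eta<1$, with the following property. Let $(X,g)$ be a complete K\"ahler manifold of dimension $n$ with $H_g\geq-1$. Fix $x\in X$ and $R\geq2$, and write $B_\rho:=B(x,\rho)$. Let $f\in C_c^\infty(B_2)$ satisfy $\int f=0$. Then there are smooth vector fields $Z_0,Z_1$ on $B_R$ such that\,$:$
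\begin{itemize}
\item[(1)] $\dv(Z_0+Z_1)=f$ and $|Z_0|\leq T$.
\item[(2)] $\int_{B_R}|Z_0|\leq C_0(|B_R|+\|f\|_1)$ and $\int_{B_R}|Z_1|\leq C_0\|f\|_1$.
\item[(3)] Every Lipschitz function $\chi:B_R\to[0,1]$ with compact support and $|\nabla\chi|\leq2$ satisfies
$$
\int\chi\,|\dv Z_1|\leq C_0\,\eta\,\Big(\|f\|_1+\int\chi^2f^2\Big).
$$
\end{itemize}
\end{theo}

\begin{proof}
We proceed in four steps. No constant denoted by $C$ will depend on $R$.

\begin{step}[Choice of the equation]\label{step1}
Choose a closed Riemannian manifold $Y$ containing an isometric copy of a neighborhood of $\overline{B_R}$. If $X$ is compact, take $Y=X$. Otherwise, take the double of a large smooth compact domain and modify the metric near its boundary. We extend $f$ by zero to $Y$.

For an integer $j\geq2$, choose a smooth function $\rho_j$ on $[0,\infty)$ with $0\leq\rho_j'\leq1$, which equals $t$ on $[0,j]$ and is constant on $[j+1,\infty)$. Put
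$$
\Gamma(t):=(8n+\rho_j(t))^2,\qquad \varepsilon:=\Gamma'/\Gamma,\qquad \mu:=3/\Gamma.
$$
Then we have
\begin{equation}\label{eq-par}
\Gamma\leq(8n+t)^2,\qquad 0\leq\varepsilon\leq\frac1{4n},\qquad 0<\mu\leq\frac{3}{64n^2}.
\end{equation}
We define $t=t(v)\geq0$ and $\sigma=\sigma(v)\geq1$, for $v\geq1$, by
\begin{equation}\label{eq-law}
\log v=\int_0^t\frac{dt'}{\Gamma(t')},\qquad \sigma=e^t.
\end{equation}
Thus $d\log\sigma=\Gamma\,d\log v$, and $\sigma(v)=cv^{p-1}$ for large $v$, where $p-1=\Gamma(j+1)$. Let $\psi=\psi_j$ be the solution given by Theorem \ref{thm-pde}, normalized by $\int_Y\psi=0$. From now on $v=\sqrt{1+|\nabla\psi|^2}$, and $t,\sigma,\Gamma,\varepsilon,\mu$ are regarded as smooth functions on $Y$. Put
$$
Z:=\frac{\sigma}{v}\nabla\psi,\qquad w:=\ip{Z}{\nabla\psi}=\frac\sigma v|\nabla\psi|^2 .
$$
Then $\dv Z=f$, $|Z|\leq\sigma$, and $\int_Yw=-\int_Yf\psi$.

\begin{claim}\label{claim-energy}
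There is $j$ for which $\int_Yw\leq3\|f\|_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-energy}]
We have $\int_0^j\Gamma^{-1}\leq1/8$, and $\Gamma\geq j^2$ on $[j,\infty)$. Hence $\log v\leq 1/8+t/j^2$. Put $q:=j^2/2$. At a point where $|\nabla\psi|\geq1$, we have $\log v>1/4$, and so $t\geq q\log v$. At such a point $w\geq\sigma v/2\geq|\nabla\psi|^q/2$. It follows that
$$
\|\nabla\psi_j\|_q^q\leq|Y|-2\int_Yf\psi_j\leq|Y|+C_{Y,f}\|\nabla\psi_j\|_q .
$$
The constant $C_{Y,f}$ comes from the $L^2$ Poincar\'e inequality of $Y$ and H\"older's inequality, and it is independent of $j$. Therefore $\limsup_{j}\|\nabla\psi_j\|_q\leq1$, and so $\limsup_j\|\nabla\psi_j\|_{q'}\leq|Y|^{1/q'}$ for every fixed $q'<\infty$.

By the Sobolev embedding, a subsequence of $\{\psi_j\}$ converges uniformly to a $1$-Lipschitz function on $Y$. Any two points of $B_2$ are joined in $B_2$ by a path of length less than $4$. Thus the oscillation of $\psi_j$ on $B_2$ is at most $5$ for some $j$. Since $f$ is supported in $B_2$ and has mean zero, we get $-\int f\psi_j\leq\frac52\|f\|_1$.
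\end{proof}

We fix such a $j$. It depends on $Y$ and $f$, but the estimates below use only (\ref{eq-par}), (\ref{eq-law}), and Claim \ref{claim-energy}.
\end{step}

\begin{step}[Positivity of the remainder]\label{step2}
On the K\"ahler manifold $B_R\times\mathbb C$, with coordinate $z$ on the flat factor, consider
$$
\Psi:=\psi+\operatorname{Re}z .
$$
It satisfies $|\nabla\Psi|=v\geq1$, so the notation of subsection \ref{subsec-2-1} applies. The vertical bundle has real rank $2n$, and hence
\begin{equation}\label{eq-mL}
m^2\leq2n|L|^2 .
\end{equation}
All the tensors involved are invariant under translations of $\mathbb C$. For an invariant vector field $W$, let $W'$ be its component tangent to $B_R$. Then $\dv W=\dv W'$. In particular $(\sigma\nu)'=Z$, and so $\dv(\sigma\nu)=f$. If we put $k:=f/\sigma$ and $\ell:=\nu(t)$, this equation and (\ref{eq-law}) give
\begin{equation}\label{eq-ell}
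\ell=\Gamma\tau=k-\alpha-m,\qquad \nabla\log\sigma=\ell\nu+\Gamma s\,\xi+\Gamma a .
\end{equation}
We now combine the horizontal and the vertical formula with different weights. Define
$$
P:=\sigma(\alpha\nu-s\xi),\qquad Q:=\mu\sigma(m\nu-a+b),
$$
$$
\cE:=\alpha^2+s^2+|a|^2+|b|^2+\mu|L|^2 .
$$

\begin{claim}\label{claim-pos}
The following inequalities hold\,$:$
\begin{align}
-\dv(P+Q)&\geq\tfrac14\sigma\cE-C\sigma k^2-w,\label{eq-c1}\\
\ell^2/\Gamma&\leq C(\cE+k^2),\label{eq-c2}\\
|(P+Q)'|^2&\leq C\sigma w\,(\cE+k^2).\label{eq-c3}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-pos}]
Write $H$ for the holomorphic sectional curvature of $B_R\times\mathbb C$ in the direction $\nu$. By (\ref{eq-hor}) and (\ref{eq-ell}),
$$
\sigma^{-1}\dv P=k\alpha-\alpha^2-\Gamma s^2-H-3\ip ab-|b|^2 .
$$
We have $\nabla\log(\mu\sigma)=(1-\varepsilon)\nabla\log\sigma$ and $\mu\Gamma=3$. Hence (\ref{eq-ver}) and (\ref{eq-ell}) give
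\begin{align*}
\sigma^{-1}\dv Q={}&\mu\big[(1-\varepsilon)km+(1+\varepsilon)\alpha m+\varepsilon m^2-2|L|^2+2\ip ab-2|b|^2\big]\\
&-3(1-\varepsilon)\big(|a|^2-\ip ab\big).
\end{align*}
In the sum, the two main terms in $\ip ab$ cancel. This is the reason for the choice $\mu=3/\Gamma$. We obtain
\begin{align*}
-\sigma^{-1}\dv(P+Q)={}&H+\alpha^2+\Gamma s^2-k\big[\alpha+(1-\varepsilon)\mu m\big]\\
&+3(1-\varepsilon)|a|^2+(3\varepsilon-2\mu)\ip ab+(1+2\mu)|b|^2\\
&+\mu\big[2|L|^2-\varepsilon m^2-(1+\varepsilon)\alpha m\big].
\end{align*}
Since $|3\varepsilon-2\mu|\leq3/4$, the second line is at least $(|a|^2+|b|^2)/2$. By (\ref{eq-par}) and (\ref{eq-mL}),
$$
\varepsilon m^2\leq\tfrac12|L|^2,\qquad (1+\varepsilon)|\alpha m|\leq|L|^2+n\alpha^2 .
$$
As $n\mu\leq1/2$, the third line is at least $(\mu|L|^2-\alpha^2)/2$. The term containing $k$ is bounded by $C|k|\sqrt{\cE}\leq\cE/4+Ck^2$. Finally, the factor $\mathbb C$ is flat and $|\nu'|=|\nabla\psi|/v\leq1$, so that
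$$
\sigma H\geq-\sigma|\nu'|^4\geq-\sigma|\nu'|^2\geq-w .
$$
This proves (\ref{eq-c1}). The inequality (\ref{eq-c2}) follows from (\ref{eq-mL}), (\ref{eq-ell}), and $\Gamma^{-1}=\mu/3$.

For (\ref{eq-c3}), we first note that $|P'|\leq C\sigma\sqrt\cE\,|\nu'|$, because $|\xi'|=|\nu'|$. The tensor $S$ vanishes on the flat factor, and $\Delta\Psi=\tr S$. Hence (\ref{eq-U}) gives $|Q'|\leq C\mu\sigma v^{-1}|S|\,|\nu'|$. By (\ref{eq-S}), the equality $\tau=\ell/\Gamma$, and (\ref{eq-c2}), we have $\mu^2v^{-2}|S|^2\leq C(\cE+k^2)$. Now (\ref{eq-c3}) follows from $\sigma|\nu'|^2\leq w$.
\end{proof}
\end{step}

\begin{step}[Integration]\label{step3}
Let $\chi$ be as in the statement (3). We multiply (\ref{eq-c1}) by $\chi^2$ and apply Stokes's theorem on $B_R$. By (\ref{eq-c3}),
\begin{align*}
-\int\chi^2\dv(P+Q)&\leq2\int\chi|\nabla\chi|\,|(P+Q)'|\\
&\leq\frac18\int\chi^2\sigma(\cE+k^2)+C\int|\nabla\chi|^2w .
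\end{align*}
Note that $\sigma k^2=f^2/\sigma\leq f^2$. After absorbing the term in $\cE$, we deduce from (\ref{eq-c2}) and Claim \ref{claim-energy} that
\begin{equation}\label{eq-key}
\int\chi^2\,\frac{\sigma\ell^2}{\Gamma}\leq C\Big(\|f\|_1+\int\chi^2f^2\Big).
\end{equation}
No volume term appears on the right hand side.
\end{step}

\begin{step}[Removal of the part with large density]\label{step4}
On the set $\{t\geq1\}$, we have $\log v\geq(8n+1)^{-2}$ by (\ref{eq-par}) and (\ref{eq-law}). There $|\nabla\psi|\geq1/C$, and hence $\sigma\leq Cw$. By Claim \ref{claim-energy},
\begin{equation}\label{eq-mass}
\int_{\{t\geq1\}}\sigma\leq C\|f\|_1 .
\end{equation}
Put $t_1:=1+2\log(1/\eta)$. Since $\int^\infty dt/(8n+t)=\infty$, there are $t_2=t_2(n,\eta)$ and a smooth function $G:[0,\infty)\to[0,1]$ such that
$$
G=1\text{ on }[0,t_1],\qquad G=0\text{ on }[t_2,\infty),\qquad |G'(t)|\leq\frac{\eta}{8n+t}.
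$$
We define $Z_0:=G(t)Z$, $Z_1:=(1-G(t))Z$, and $T:=e^{t_2}$. The statement (1) is then clear. The statement (2) follows from $|Z|\leq\sigma$ and (\ref{eq-mass}), since $\sigma\leq e$ on $\{t\leq1\}$.

It remains to estimate
$$
\dv Z_1=(1-G(t))f-G'(t)\,\sigma\ell .
$$
This function vanishes outside $\{t\geq t_1\}$. On that set we have $1\leq\eta\sqrt\sigma$, and $|G'(t)|\leq\eta/\sqrt\Gamma$ by (\ref{eq-par}). The Cauchy--Schwarz inequality yields
$$
\int\chi\,|\dv Z_1|\leq\eta\Big(\int_{\{t\geq1\}}\sigma\Big)^{1/2}
\Big(2\int\chi^2\Big(f^2+\frac{\sigma\ell^2}{\Gamma}\Big)\Big)^{1/2}.
$$
The statement (3) now follows from (\ref{eq-key}) and (\ref{eq-mass}).
\end{step}
This completes the proof of Theorem \ref{thm-flux}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}\label{subsec-3-2}

Throughout this subsection, $(X,g)$ is complete with $H_g\geq-K$, and we fix $R:=48C_0$. Distance spheres have measure zero, since the gradient of a distance function has norm one almost everywhere. When $Kr^2\leq1$, we may rescale $g$ so that $r=1$ and $H_g\geq-1$. After this rescaling we use the cut-off function
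$$
\kappa:=\min\Big\{1,\frac{(R-1-d(x,\cdot))_+}{R-3}\Big\}.
$$
It equals $1$ on $B_2$, has compact support in $B_R$, and satisfies $|\nabla\kappa|\leq2/R$.

\begin{lemm}\label{lem-double}
If $\sqrt K\,r\leq1$, then $|B(x,2r)|\leq C|B(x,r)|$.
\end{lemm}

\begin{proof}
We rescale so that $r=1$. Let $f_+$ be any smooth function with values in $[0,1]$ and compact support in $B_2\setminus\overline{B_1}$, and put $I:=\int f_+$. Choose $0\leq f_-\in C_c^\infty(B_{1/2})$ with $\int f_-=I$. We apply Theorem \ref{thm-flux} to $f:=f_+-f_-$ with $\eta:=1/(12C_0)$.

Let $\zeta$ be a $2$-Lipschitz function with values in $[0,1]$, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. The function $\chi:=\zeta+\kappa-1$ is admissible in Theorem \ref{thm-flux} (3). It vanishes on the support of $f_-$, so that $\int\chi f=I$ and $\int\chi^2f^2\leq I$. Further we have
$$
\int\ip{Z_0+Z_1}{\nabla\kappa}=-\int\kappa f=0.
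$$
Using $\|f\|_1=2I$, we obtain
\begin{align*}
I&=-\int\ip{Z_0}{\nabla\zeta}+\int\ip{Z_1}{\nabla\kappa}+\int\chi\dv Z_1\\
&\leq2T|B_1|+\frac{4C_0}{R}I+3C_0\eta I\leq 2T|B_1|+\frac I2 .
\end{align*}
Taking the supremum over $f_+$, we get $|B_2|\leq(1+4T)|B_1|$.
\end{proof}

Next we bound from below the area of a hypersurface that bisects a ball. We denote the $(2n-1)$-dimensional Hausdorff measure by $\mathcal H$.

\begin{lemm}\label{lem-half}
Let $B=B(x,r)$ with $R\sqrt K\,r\leq1$. Let $E\subset X$ be an open set with smooth boundary such that $|E\cap B|=|B|/2$. Then
$$
|B|\leq Cr\,\mathcal H\big(\partial E\cap B(x,Rr)\big).
$$
\end{lemm}

\begin{proof}
We rescale so that $r=1$. By Lemma \ref{lem-double}, there is $M=M(n)\geq1$ with $|B_R|\leq M|B|$. Choose $f_+\in C_c^\infty(B\cap E)$ and $f_-\in C_c^\infty(B\setminus\overline E)$, both with values in $[0,1]$ and with integral $|B|/4$. We apply Theorem \ref{thm-flux} to $f:=M(f_+-f_-)$ with $\eta:=1/(16C_0M)$. Note that $\|f\|_1=M|B|/2$ and $\int f^2\leq M^2|B|/2$. Stokes's theorem on $E$ gives
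\begin{align*}
\frac{M|B|}4=\int_E\kappa f
&\leq T\,\mathcal H(\partial E\cap B_R)+\frac2R\int_{B_R}|Z_0|+\int\kappa\,|\dv Z_1|\\
&\leq T\,\mathcal H(\partial E\cap B_R)+\frac{3C_0}{R}M|B|+C_0\eta M^2|B| .
\end{align*}
Each of the last two terms equals $M|B|/16$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We take $C_n\geq5R$ large. The statement (1) is Lemma \ref{lem-double}. We deduce (2) from Lemma \ref{lem-half} by a standard covering argument.

Let $c$ be a median of $u$ on $B$, and let $\lambda>c$ be a regular value of $u$. The set $E:=\{u>\lambda\}$ has smooth boundary, and $|E\cap B|\leq|B|/2$. Fix $y\in E\cap B$, and let $\gamma$ be a minimizing unit speed geodesic from $x$ to $y$. Consider the balls $B(\gamma(\rho),r-\rho)$ for $0\leq\rho\leq d(x,y)$, followed by the balls centered at $y$ with radius decreasing from $r-d(x,y)$ to $0$. All of them contain $y$ and lie in $B$. Along this family, the proportion of the volume occupied by $E$ varies continuously. It starts at a value at most $1/2$ and is eventually $1$. Hence it equals $1/2$ for some ball $B^y$ of the family.

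Write $\Lambda B^y$ for the concentric ball with $\Lambda$ times the radius. By the Vitali covering lemma, there are countably many points $y_i$ such that the balls $RB^{y_i}$ are disjoint and the balls $5RB^{y_i}$ cover $E\cap B$. Each $RB^{y_i}$ is contained in $B^*:=B(x,(R+1)r)$. By Lemmas \ref{lem-double} and \ref{lem-half},
$$
|\{u>\lambda\}\cap B|\leq C\sum_i|B^{y_i}|\leq Cr\,\mathcal H(\{u=\lambda\}\cap B^*).
$$
The same argument applies to $\{u<\lambda\}$ for regular values $\lambda<c$. By Sard's theorem and the coarea formula, integration in $\lambda$ gives
$$
\int_B|u-u_B|\leq2\int_B|u-c|\leq Cr\int_{B^*}|\nabla u|. \qedhere
$$
\end{proof}

\subsection{Proof of Corollary \ref{cor-eigen} and Corollary \ref{cor-harnack}}\label{subsec-3-3}

\begin{proof}[Proof of Corollary \ref{cor-eigen}]
Let $N$ be the least positive integer with $N\geq4C_n\sqrt KD$, and put $\rho:=D/N$. Theorem \ref{thm-main} applies to all radii up to $4\rho$. Take a maximal $\rho$-separated set $\{x_i\}$, so that the balls $B^i:=B(x_i,\rho)$ cover $X$. We call $x_i$ and $x_j$ neighbors if $d(x_i,x_j)\leq3\rho$.

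By doubling, each point has at most $C$ neighbors, and neighbors satisfy $|B^i|\leq C|B^j|$. For neighbors, the Poincar\'e inequality on $B(x_i,4\rho)$ gives
$$
|u_{B^i}-u_{B^j}|\leq\frac{C\rho}{|B^i|}\int_X|\nabla u| .
$$
Subdividing a minimizing geodesic, we can join $x_1$ to any $x_i$ in at most $N$ steps between neighbors. Hence there are at most $C^N$ balls, and their volumes agree up to a factor $C^N$. Summing along these chains, we obtain
$$
\int_X|u-u_{B^1}|\leq\sum_i\Big(\int_{B^i}|u-u_{B^i}|+|B^i|\,|u_{B^i}-u_{B^1}|\Big)\leq C^ND\int_X|\nabla u| .
$$
Thus Cheeger's isoperimetric constant $h$ is at least $(C^ND)^{-1}$, and Cheeger's inequality $\lambda_1\geq h^2/4$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-harnack}]
By Theorem \ref{thm-main} with $K=0$, the hypotheses of Theorem \ref{thm-GS} are satisfied. This gives everything except the Liouville property. For a positive harmonic function $u$ and $\delta>0$, apply (1) to the stationary solution $u-\inf_Xu+\delta$. Letting $r\to\infty$, we get $\sup_Xu-\inf_Xu\leq C\delta$. Hence $u$ is constant.
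\end{proof}

\subsection{Proof of Theorem \ref{thm-ex}}\label{subsec-3-4}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
Put $d:=n-1$, and consider the K\"ahler quotient
$$
X:=\Sigma/S^1,\qquad \Sigma:=\{(z,w)\in\mathbb C^2\times\mathbb C^d\,|\,|z|^2-|w|^2=1\},
$$
for the free action $(z,w)\mapsto(e^{\sqrt{-1}\theta}z,e^{-\sqrt{-1}\theta}w)$. It is a complete K\"ahler manifold of dimension $n$. The second fundamental form $\mathrm{II}$ of $\Sigma$ is the restriction of a $J$-invariant symmetric form. For a unit vector $e\in T\Sigma$ orthogonal to the orbits, the Gauss equation and O'Neill's formula therefore give
$$
H_g([e])=\mathrm{II}(e,e)^2+3\,\mathrm{II}(e,e)^2\geq0 .
$$

Put $y:=|w|^2$. On $\{y>0\}$ the metric is
$$
g=\frac{1+2y}{4y(1+y)}\,dy^2+(1+y)\,g_{\mathbb P^1}+y\,g_{\mathbb P^{d-1}}+\frac{y(1+y)}{1+2y}\,\vartheta^2 .
$$
Here the Fubini--Study metrics have holomorphic sectional curvature $4$, and $\vartheta$ is a connection form on a circle bundle over $\mathbb P^1\times\mathbb P^{d-1}$. The volume density is proportional to $(1+y)y^{d-1}$. The function $h:=(|z_1|^2-|z_2|^2)/|z|^2$ is an eigenfunction on $\mathbb P^1$ with eigenvalue $8$. It follows that $u:=\varphi(y)h$ is harmonic if
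\begin{equation}\label{eq-ode}
\Big(\frac{(1+y)^2y^d}{1+2y}\,\varphi'\Big)'=2y^{d-1}\varphi .
\end{equation}
This equation has a regular singular point at $y=0$ with exponents $0$ and $1-d$. So it has a solution $\varphi$ which is analytic on $[0,\infty)$ with $\varphi(0)=1$. Then $u$ is a smooth non-constant harmonic function on $X$.

Integrating (\ref{eq-ode}) from $0$, we see first that $\varphi$ is positive and increasing, and then that
$$
\frac{\varphi'}{\varphi}\leq\frac2d\cdot\frac{1+2y}{(1+y)^2}\leq\frac4{d(1+y)} .
$$
Hence $|u|\leq(1+|w|^2)^{4/d}$. Since $|w|$ is $1$-Lipschitz on $X$, the growth of $u$ is as claimed.
\end{proof}

\section{Open problems related to lower bounds of holomorphic sectional curvature}\label{Sec-4}

Our constants depend on $n$ through (\ref{eq-mL}), whereas the bound of \cite{FWY26} is independent of $n$. This suggests the following analogue of the theorem of Zhong--Yang \cite{ZY84}. In view of Theorem \ref{thm-ex}, a proof would probably have to avoid gradient estimates.

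\begin{prob}
Let $(X,g)$ be a compact K\"ahler manifold of diameter $D$ with $H_g\geq0$. Is $\lambda_1D^2$ bounded below by a constant independent of the dimension? Does $\lambda_1\geq\pi^2/D^2$ hold?
\end{prob}

By Corollary \ref{cor-harnack}, harmonic functions satisfy a scale invariant H\"older estimate with an exponent depending only on $n$. By Theorem \ref{thm-ex}, this exponent is at most $8/(n-1)$ for $n\geq10$.

\begin{prob}
What is the optimal H\"older exponent for harmonic functions on complete K\"ahler manifolds of dimension $n$ with $H_g\geq0$? Does the Cheng--Yau estimate hold in dimension two?
\end{prob}

\end{document}
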